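\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Bu}{\mathbf{u}}
\newcommand{\Bv}{\mathbf{v}}
\newcommand{\Bw}{\mathbf{w}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\By}{\mathbf{y}}
\newcommand{\Bz}{\mathbf{z}}
\newcommand{\BG}{\mathbf{G}}
\newcommand{\Ba}{\boldsymbol{\alpha}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
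\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Prime and square-free values of singular polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible integer polynomial of degree $d$, however singular, takes prime values with the frequency predicted by Bateman and Horn, unless it is a polynomial in boundedly many forms of degree at most $7d/12$. It takes square-free values with the predicted frequency unless it is a polynomial in boundedly many forms of degree less than $d/3$. Once the number of essential variables exceeds an absolute constant, this settles the first problem for all irreducible cubic polynomials and the second for all irreducible polynomials of degree at most six.
\end{abstract}

\maketitle

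\section{Introduction}

Let $F\in\bZ[x_1,\dots,x_n]$ have degree $d\ge2$ and be irreducible over $\bQ$. We ask how often $F(\Bx)$ is prime, and how often it is $k$-free, without assuming that $F$ is smooth or that it has any special shape. Put
\begin{align*}
\pi_F(B)&=\#\{\Bx\in\bZ^n:|x_i|\le B,\ |F(\Bx)|\text{ is prime}\},\\
N_{F,k}(B)&=\#\{\Bx\in\bZ^n:|x_i|\le B,\ F(\Bx)\text{ is $k$-free}\},
\end{align*}
and let $\rho_F(m)$ be the number of zeros of $F$ in $(\bZ/m\bZ)^n$. The Bateman--Horn conjecture in several variables is the formula
\begin{equation}\label{BH}
\pi_F(B)=(\fS_F+o(1))\frac{(2B)^n}{d\log B},\qquad
\fS_F=\prod_p\frac{1-\rho_F(p)p^{-n}}{1-p^{-1}},
\end{equation}
and for $k\ge2$ one expects that
\begin{equation}\label{KF}
N_{F,k}(B)=(C_{F,k}+o(1))(2B)^n,\qquad
C_{F,k}=\prod_p\Bigl(1-\frac{\rho_F(p^k)}{p^{nk}}\Bigr).
\end{equation}
Both products converge, and they vanish only when one of their factors does.

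For $n=1$, Hooley \cite{Hoo} proved \eqref{KF} with $k=d-1$, and the square-free values of quartics were recently treated in \cite{OAI1}. For arbitrary $F$ in any number of variables, Lapkova and Xiao \cite{LX1,LX2} obtained \eqref{KF} when $k\ge(3d+1)/4$ or $k=d-1$. For square-free values this reaches $d=3$. Granville \cite{Gran} and Poonen \cite{Poo} have results in every degree under the $abc$-conjecture, the latter for a weaker notion of density.

Other results need a hypothesis on $F$, and these hypotheses are mainly of two kinds. The first is special algebraic structure. Greaves \cite{Gre} proved \eqref{KF} for binary forms with $d\le2k+2$, and Xiao \cite{X} treated decomposable forms with $d\le nk+2$. The theorems on primes of Friedlander and Iwaniec \cite{FI}, Heath-Brown \cite{HB} and Maynard \cite{May} also depend on norm forms.

The second kind of hypothesis is smoothness. Let $\sigma_m(F)$ be the codimension in $\bC^n$ of the set on which the leading form of $F$ vanishes to order at least $m$. Using the method of Birch \cite{Bir}, Destagnol and Sofos \cite{DS} proved \eqref{BH} when $\sigma_2(F)>\max\{3,(d-1)2^{d-1}\}$, and \eqref{KF} with $k=2$ when $\sigma_2(F)>(d-1)2^d/3$. This says nothing about a polynomial whose singular locus has small codimension, no matter how many variables it involves.

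We prove that a counterexample to either conjecture has to be built from a bounded number of forms of low degree. Throughout, forms have rational coefficients and positive degree. We say that $F$ is \emph{a polynomial in} $G_1,\dots,G_r$ if $F\in\bQ[G_1,\dots,G_r]$. There is a number $R(d)$, depending only on $d$, for which the following two theorems hold.

\begin{theorem}\label{MT1}
Let $F\in\bZ[x_1,\dots,x_n]$ be irreducible over $\bQ$, of degree $d\ge2$. Then \eqref{BH} holds, unless $F$ is a polynomial in at most $R(d)$ forms of degree at most $7d/12$.
\end{theorem}

\begin{theorem}\label{MT2}
Let $F$ be as in Theorem \ref{MT1} and let $k\ge2$. Then \eqref{KF} holds, unless $F$ is a polynomial in at most $R(d)$ forms of degree less than $d/(k+1)$.
\end{theorem}

The number of \emph{essential variables} of $F$ is the least $r$ such that $F$ is a polynomial in $r$ linear forms.

\begin{corollary}\label{Cor}
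Let $F$ be as in Theorem \ref{MT1}.
\begin{itemize}
\item[(a)] Suppose that $F$ has more than $R(d)$ essential variables. Then \eqref{BH} holds if $d\le3$, and \eqref{KF} holds if $d\le2k+2$.
\item[(b)] If $d=5$ and $\sigma_3(F)>R(5)$, then \eqref{BH} holds.
\item[(c)] In every degree, \eqref{KF} holds if $\sigma_{k+2}(F)>R(d)$.
\end{itemize}
\end{corollary}

\begin{proof}
In (a), the exceptional forms in the two theorems are linear. For the other parts, suppose that $F$ is a polynomial in $r$ forms of degree less than $d/(m-1)$. Its leading form is then a linear combination of products of at least $m$ of them. It therefore vanishes to order at least $m$ on their common zero set, and $\sigma_m(F)\le r$. Take $m=3$ for (b) and $m=k+2$ for (c).
\end{proof}

Thus Greaves's range $d\le2k+2$ is valid for every irreducible polynomial with enough essential variables. In any degree, double and triple points do not obstruct the square-free sieve. As an example of (b), let $Q$ and $C$ be non-singular quadratic and cubic forms in two large disjoint sets of variables. Then $F=QC+1$ satisfies \eqref{BH}, although $\sigma_2(F)=2$.

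The constant $7/12$ cannot be replaced by any constant below $1/2$ without solving Landau's problem. Indeed, if $G$ is a non-singular form of degree at least two in many variables, then $F=G^2+1$ has $\sigma_3(F)=n$ and $\fS_F>0$. Such an improvement would therefore give infinitely many primes $m^2+1$. For $d\le6$ there is no integer in $(d/2,7d/12]$, so in these degrees Theorem \ref{MT1} already holds with $1/2$. Under the generalized Riemann hypothesis our proof gives $1/2$ in every degree.

Our results have two limitations. The number $R(d)$ is extremely large, so we obtain nothing new in few variables. Also, a proof of Vojta's conjecture, and hence of the $abc$-conjecture, has just been announced \cite{OAI2}, and that conjecture may be expected to yield \eqref{KF} in general. We make no use of it. We are not aware of any route from Vojta's conjecture to Theorem \ref{MT1}.

The paper is arranged as follows. Section \ref{Prelim} recalls Schmidt's regularization \cite{Sch}, which was applied to equations in prime variables by Cook and Magyar \cite{CM} and by Xiao and Yamagishi \cite{XY}. In Section \ref{Circle} we use it to write $F=\Phi(G_1,\dots,G_r)$, where the values of the $G_i$ behave like free variables of sizes $B^{\deg G_i}$. Outside the exceptional cases, one of these new variables is long compared with the values of $F$, and we work in that variable alone. Section \ref{Zeros} proves Theorem \ref{MT1} in this way using zero-density estimates. Section \ref{Sieve} proves Theorem \ref{MT2} using the sieve argument of Hooley \cite{Hoo}.

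\section{Preliminaries}\label{Prelim}

For a form $G$ of degree at least two, let $h(G)$ be the least number of products of two forms whose sum is $G$, and put $h(0)=0$. Call a system of forms \emph{$H$-regular} if its linear members are linearly independent and, for each $l\ge2$, every non-trivial rational linear combination of its members of degree $l$ has $h\ge H$. The next lemma is \cite[Proposition 1]{CM}, applied to the homogeneous parts of $F$.

\begin{lemma}\label{regular}
Let $\psi:\bN\to\bN$ be non-decreasing. Every $F\in\bQ[x_1,\dots,x_n]$ of degree $d$ is a polynomial in a $\psi(r)$-regular system of $r$ integral forms of degree at most $d$, where $r$ is bounded in terms of $d$ and $\psi$.
\end{lemma}

We shall work in \emph{weighted boxes}
\begin{equation}\label{box}
\cU=\{\Bu\in\bZ^r:|u_i|\le cB^{d_i}\},
\end{equation}
where $c\ge1$ and the positive integers $d_i$ are fixed. The symbols $\bP$ and $\bE$ denote proportion and mean over such a box, or over the box formed by some of its coordinates. We need the sieve of Ekedahl \cite{Eke} for boxes with unequal sides, which is \cite[Lemma 5.1]{Poo}.

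\begin{lemma}\label{Ekedahl}
If $A_1,A_2\in\bZ[\Bu]$ are coprime in $\bQ[\Bu]$, then
\[\lim_{M\to\infty}\limsup_{B\to\infty}\bP\bigl(\text{some prime $p>M$ divides $A_1(\Bu)$ and $A_2(\Bu)$}\bigr)=0.\]
\end{lemma}

\begin{lemma}\label{divis}
Let $A\in\bZ[\Bu]$ be non-zero.
\begin{itemize}
\item[(a)] We have $\bP(A(\Bu)=0)\ll1/B$, and $\bP(p\mid A(\Bu))\ll1/p+1/B$ for all primes $p$.
\item[(b)] For each $\ep>0$ there is $q_0$ such that $\bP(q\mid A(\Bu))\le\ep$ whenever $q,B\ge q_0$.
\item[(c)] The mean of $(|A(\Bu)|/\varphi(|A(\Bu)|))^2$ over those $\Bu$ with $A(\Bu)\ne0$ is $O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows by induction on the number of variables, since all sides of $\cU$ have length at least $B$.

For (b), choose $p_0$ so that (a) gives the result when $q$ has a prime factor exceeding $p_0$. The zeros of $A$ in $\bZ_p^r$ have measure zero. Hence there is $T$ such that $\bP(p^T\mid A(\Bu))\le\ep$ for all $p\le p_0$ and all large $B$. Every large $q$ is divisible by a prime $p>p_0$ or by one of these powers $p^T$.

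For (c), use $(a/\varphi(a))^2\ll\sum_{q\mid a}\mu^2(q)q^{-1/2}$. The terms with $q>B$ contribute $O(1)$ by the divisor bound. For square-free $q\le B$ we have $\bP(q\mid A(\Bu))\ll q^{-3/4}$.
\end{proof}

\begin{lemma}\label{LW}
If $\Psi\in\bZ[u_1,\dots,u_r]$ is irreducible over $\bQ$, then the series $\sum_p(\rho_\Psi(p)p^{1-r}-1)/p$ converges.
\end{lemma}

\begin{proof}
Let $K$ be the field of definition of a geometric component of $\Psi=0$. For large $p$, the number of components defined over $\bF_p$ equals the number $\tau(p)$ of prime ideals of $K$ of norm $p$. The Lang--Weil bound \cite{LW} gives $\rho_\Psi(p)p^{1-r}=\tau(p)+O(p^{-1/2})$. Now apply the prime ideal theorem.
\end{proof}

\section{The circle method}\label{Circle}

The following proposition defines $R(d)$, and it underlies both theorems.

\begin{proposition}\label{model}
There is $R(d)$ with the following property. Let $F\in\bZ[x_1,\dots,x_n]$ be irreducible of degree $d$. After a change of variables in $\operatorname{GL}_n(\bZ)$ we can write $F=\Phi(\BG)$, where $\Phi\in\bQ[u_1,\dots,u_r]$, $r\le R(d)$, and $\BG=(G_1,\dots,G_r)$ consists of integral forms of degrees $d_i\le d$, in such a way that the following hold. Put $D=d_1+\dots+d_r$, fix a box $\cB\subset[-1,1]^n$, and let
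\[\nu(\Bu)=\#\{\Bx\in B\cB\cap\bZ^n:\BG(\Bx)=\Bu\}.\]
\begin{itemize}
\item[(a)] We have $\nu(\Bu)\ll B^{n-D}$ for all $\Bu\in\bZ^r$.
\item[(b)] Let $d_j\ge2$ and $L\in\bN$. Suppose that $\Bu,\Bu'$ differ only in the $j$-th coordinate, and by a multiple of $L!$ of size at most $B^{d_j}/L^2$. Then
\[\nu(\Bu)-\nu(\Bu')\ll B^{n-D}/L.\]
\item[(c)] $\Phi$ is irreducible, and it has degree $d$ when $u_i$ is given weight $d_i$.
\end{itemize}
The implied constants depend only on $\BG$ and $\cB$.
\end{proposition}

Write $\ee(z)=\exp(2\pi iz)$. We use Weyl's inequality in the form due to Birch \cite[\S2]{Bir} and Schmidt \cite[\S\S13--15 and Proposition III]{Sch}. The polynomial $f$ below disappears on differencing.

\begin{lemma}\label{Weyl}
Given $l\ge2$, $t\ge1$, $K>0$ and $0<\eta<1$, there is $H$ such that the following holds. Let $g_1,\dots,g_t$ be an $H$-regular system of integral forms of degree $l$ in $m$ variables, and let $P$ be large in terms of these data. Suppose that
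\[\Bigl|\sum_{\Bw\in I\cap\bZ^m}\ee\bigl(\alpha_1g_1(\Bw)+\dots+\alpha_tg_t(\Bw)+f(\Bw)\bigr)\Bigr|\ge P^{m-K}\]
for some $\Ba\in\bR^t$, some real polynomial $f$ of degree less than $l$, and some box $I\subset[-P,P]^m$. Then there is a positive integer $q\le P^\eta$ with $\|q\alpha_i\|\le P^{\eta-l}$ for all $i$.
\end{lemma}

Apply Lemma \ref{regular} with a function $\psi$ that grows sufficiently fast in terms of $d$. Let $G_1,\dots,G_t$ be the non-linear forms obtained, and put $s=r-t$ and $m=n-s$. After a unimodular change of variables we may write $\Bx=(\By,\Bz)\in\bZ^s\times\bZ^m$ and replace the linear forms by $y_1,\dots,y_s$. Setting one variable equal to zero lowers $h$ by at most one. So the forms $g_i(\Bz)=G_i(\mathbf0,\Bz)$, $i\le t$, are $(\psi(r)-r)$-regular.

Write $\cB=\cB_1\times\cB_2$ accordingly. For $\Ba\in\bR^t$ and $\By\in\bZ^s$ with $|\By|\le B$, where $|\cdot|$ is the sup norm, put
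\begin{align*}
S_B(\Ba;\By)&=\sum_{\Bz\in B\cB_2\cap\bZ^m}\ee\Bigl(\sum_{i\le t}\alpha_iG_i(\By,\Bz)\Bigr),\\
\cH_B(\Ba)&=\min_{q\in\bN}\max\bigl\{q,B^{d_1}\|q\alpha_1\|,\dots,B^{d_t}\|q\alpha_t\|\bigr\}.
\end{align*}

\begin{lemma}\label{decay}
Let $K=r+2$. Uniformly for $B\ge1$, $\Ba\in\bR^t$ and $|\By|\le B$, we have
\[S_B(\Ba;\By)\ll B^m\cH_B(\Ba)^{-K}.\]
\end{lemma}

\begin{proof}
Put $\Delta=1/(K+1)$. We first show that
\begin{equation}\label{minor}
\cH_B(\Ba)\ge B^\Delta\quad\Longrightarrow\quad S_B(\Ba;\By)\ll B^{m-Kd}.
\end{equation}
Suppose that $B$ is large and $|S_B(\Ba;\By)|>B^{m-Kd}$. Let $\eta=\Delta(d+1)^{-d}$. We approximate the $\alpha_i$ by descending through the degrees. Assume that, for some $l\ge2$ and $B^\eta\le M\le B^{1/2}$, we have found $q$ with
\begin{equation}\label{step}
q\le M,\qquad B^{d_i}\|q\alpha_i\|\le M\quad\text{whenever }d_i>l.
\end{equation}
For $l=d$ we may take $q=1$ and $M=B^\eta$.

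Put $P=B/M$. Split the range of $\Bz$ into $O(M^m)$ sets of the shape $\Bz_0+q\Bw$, with $\Bw$ in a box inside $[-P,P]^m$. On one of them the sum is $\gg P^mB^{-Kd}$. For $d_i>l$ write $\alpha_i=a_i/q+\beta_i$, with $|\beta_i|\le M/(qB^{d_i})$. The term $a_iG_i/q$ is constant modulo one on this set. The partial derivatives of order $j\ge1$ of $\beta_iG_i(\By,\Bz_0+q\Bw)$ with respect to $\Bw$ are
\[\ll Mq^{j-1}B^{-j}\le P^{-j}.\]
Partial summation therefore removes all terms with $d_i>l$, at the cost of a bounded factor and a passage to a smaller box.

The remaining phase has degree at most $l$, and its part of degree $l$ is $\sum_{d_i=l}q^l\alpha_ig_i(\Bw)$. The sum has size at least $P^{m-2Kd-1}$. If $\psi(r)$ is large enough in terms of $d$ and $r$, then Lemma \ref{Weyl} provides $q'\le M$ with
\[\|q'q^l\alpha_i\|\le P^{\eta-l}\le M^{l+1}B^{-l}\qquad(d_i=l).\]
If no form has degree $l$, take $q'=1$. In either case \eqref{step} holds with $(l,q,M)$ replaced by $(l-1,q'q^l,M^{d+1})$. After $d-1$ steps we find that $\cH_B(\Ba)<B^\Delta$, which proves \eqref{minor}.

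Put $L=\cH_B(\Ba)$. Since $L\le B^d$, the lemma follows from \eqref{minor} when $L\ge B^\Delta$, and it is trivial when $L\le2$. In the remaining range we rescale. Write
\[\alpha_i=a_i/q+\gamma_iB^{-d_i},\qquad L=\max\{q,q|\gamma_1|,\dots,q|\gamma_t|\}.\]
Splitting into residue classes modulo $q$ shows that $B^{-m}S_B(\Ba;\By)$ equals
\begin{equation}\label{major}
q^{-m}\sum_{\Bz\bmod q}\ee\Bigl(\sum_i\frac{a_iG_i(\By,\Bz)}q\Bigr)
\int_{\cB_2}\ee\Bigl(\sum_i\gamma_iG_i(\By/B,\boldsymbol\zeta)\Bigr)d\boldsymbol\zeta+O(L/B).
\end{equation}
Let $P=L^{K+1}<B$ and $\alpha_i'=a_i/q+\gamma_iP^{-d_i}$. Choose $\By'\equiv\By\pmod q$ with $|\By'|\le P$ and $|\By'/P-\By/B|\le q/P$. Using \eqref{major} at both scales, we get
\[B^{-m}S_B(\Ba;\By)=P^{-m}S_P(\Ba';\By')+O(L^{-K}).\]
By \eqref{minor} at scale $P$, it remains to check that $\cH_P(\Ba')\ge L=P^\Delta$. Suppose that fractions $a_i'/q'$ gave a smaller value. Then
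\[|a_i/q-a_i'/q'|\le2LP^{-2}<1/(qq'),\]
so $a_i'/q'=a_i/q$ for all $i$. It follows that $q'<L$ and $q'|\gamma_i|<L$ for all $i$, which contradicts $\cH_B(\Ba)=L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
If $t=0$ then (a) is trivial and (b) is empty. Otherwise write $\Bu=(u_1,\dots,u_t,\By)$. We have $\nu(\Bu)=0$ unless $\By\in B\cB_1$, and in that case
\[\nu(\Bu)=\int_{[0,1]^t}S_B(\Ba;\By)\,\ee(-\alpha_1u_1-\dots-\alpha_tu_t)\,d\Ba.\]
The set where $\cH_B(\Ba)\le L$ has measure $O(L^{t+1}B^{s-D})$. Lemma \ref{decay} and a dyadic summation give
\begin{equation}\label{tail}
\int_{\cH_B(\Ba)\ge L}|S_B(\Ba;\By)|\,d\Ba\ll B^{n-D}/L.
\end{equation}
The case $L=1$ is (a). In the situation of (b), we have $\|(u_j-u_j')\alpha_j\|\le1/L$ whenever $\cH_B(\Ba)\le L$. So (b) also follows from \eqref{tail}.

The $G_i$ are algebraically independent. Indeed, a non-zero polynomial has $O(B^{D-1})$ zeros in the box \eqref{box}, and by (a) these account for only $O(B^{n-1})$ points of $[-B,B]^n$. Hence the degree of $A(\BG)$ equals the weighted degree of $A$ for every $A\in\bQ[\Bu]$. This gives (c).
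\end{proof}

\section{Zero-density estimates}\label{Zeros}

In this section we prove Theorem \ref{MT1}. For rational $m$, put $\vartheta(m)=\log|m|$ if $|m|$ is a prime, and $\vartheta(m)=0$ otherwise. We need to count primes in short progressions whose moduli come from a very sparse set. The following lemma is a short-interval version of a theorem of Alford, Granville and Pomerance \cite[Theorem 2.1]{AGP}, and we follow their method.

\begin{lemma}\label{PNT}
Fix $\delta,\ep,\eta>0$. For large $X$ there is a set $\cD(X)$ of $O_{\delta,\ep,\eta}(1)$ positive integers, all tending to infinity with $X$, with the following property. Suppose that $\gcd(a,q)=1$, that no member of $\cD(X)$ divides $q$, and that $I\subset[\eta X,X]$ is an interval of length $Z\ge qX^{7/12+\delta}$. Then
\[\Bigl|\sum_{\substack{m\in I\\ m\equiv a\ (\mathrm{mod}\ q)}}\vartheta(m)-\frac Z{\varphi(q)}\Bigr|\le\frac{\ep Z}{\varphi(q)}.\]
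\end{lemma}

\begin{proof}
Let $N(\sigma,T,\chi)$ count the zeros $\beta+i\gamma$ of $L(s,\chi)$ with $\beta\ge\sigma$ and $|\gamma|\le T$. For $1/2\le\sigma\le1$, $T\ge2$ and any fixed $b>12/5$, we have
\begin{equation}\label{density}
\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll(qT)^{b(1-\sigma)},\qquad
\sum_{q\le T}\ \sideset{}{^*}\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll T^{O(1-\sigma)}.
\end{equation}
The first bound combines theorems of Huxley \cite{Hux} and Jutila \cite{Jut}. The second, in which $\chi$ is primitive, is due to Gallagher \cite{Gal}.

Let $\lambda$ be a large constant. Let $\cD(X)$ consist of the conductors, up to $X$, of those primitive characters having a zero with $\beta>1-\lambda/\log X$ and $|\gamma|\le X$. By \eqref{density} there are $O_\lambda(1)$ of them. By the Vinogradov--Korobov zero-free region, no fixed integer lies in $\cD(X)$ once $X$ is large.

Prime powers contribute $O(X^{1/2}\log X)$, so we may replace $\vartheta$ by $\Lambda$. Bound the indicator function of $I$ above and below by smooth functions $f$, supported in an interval of length $O(Z)$ inside $[\eta X/2,2X]$, with $f^{(j)}\ll_j Z^{-j}$ and $|\int f-Z|\le\ep Z/3$. The Mellin transform of $f$ satisfies
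\[\widetilde f(\beta+i\gamma)\ll_jZX^{\beta-1}\min\{1,(X/(Z|\gamma|))^j\}.\]
In the explicit formula we may therefore discard the zeros with $|\gamma|>T=X^{1+\delta/2}/Z$. This gives
\[\sum_{m\equiv a\ (\mathrm{mod}\ q)}\Lambda(m)f(m)=\frac1{\varphi(q)}\int f+O\Bigl(\frac Z{\varphi(q)}\sum_{\chi\bmod q}\sum_{|\gamma|\le T}X^{\beta-1}+\log^2X\Bigr),\]
where the inner sum is over non-trivial zeros.

Now $qT\le X^{5/12-\delta/2}$, so the zeros with $\beta<1/2$ contribute $o(1)$ to the double sum. If $b$ is close enough to $12/5$, the first bound in \eqref{density} is $O(X^{(1-\delta)(1-\sigma)})$. By the hypothesis on $q$, no zero in the sum has $\beta>1-\lambda/\log X$. Dividing the range of $\beta$ into intervals of length $1/\log X$, we see that the double sum is $O(\exp(-\delta\lambda))+o(1)$. It remains to choose $\lambda$ large.
\end{proof}

Under the generalized Riemann hypothesis the lemma holds with $1/2$ in place of $7/12$. This justifies the remark made in the introduction.

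Suppose now that $F$ is not exceptional in the sense of Theorem \ref{MT1}, and apply Proposition \ref{model}. Then $\Phi$ involves a variable $u$ of weight $e>7d/12$, and in particular $e\ge2$. Let $\Bv$ denote the other variables. Since $2e>d$, we have
\[\kappa\Phi=A(\Bv)u+C(\Bv)\]
with $\kappa\in\bN$ and $A,C\in\bZ[\Bv]$. Here $A$ is non-zero and has weighted degree at most $d-e$. The polynomials $A$ and $C$ are coprime over $\bQ$, because $\Phi$ is irreducible.

For $W=\prod_{p\le w}p$, put $\vartheta_w(m)=W/\varphi(W)$ if $m$ is an integer coprime to $W$, and $\vartheta_w(m)=0$ otherwise.

\begin{proposition}\label{compare}
For every box $\cB\subset[-1,1]^n$ we have
\[\lim_{w\to\infty}\limsup_{B\to\infty}B^{-n}\Bigl|\sum_{\Bx\in B\cB\cap\bZ^n}(\vartheta-\vartheta_w)(F(\Bx))\Bigr|=0.\]
\end{proposition}

\begin{proof}
Fix an integer $L>\kappa$ and put $Q=L!$. Take $w\ge Q$ large, and let $B$ be large in terms of $w$. Implied constants will not depend on $L$ or $w$.

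Put $Y=\lfloor B^e/(w^2Q)\rfloor$. Cover a weighted box containing the support of $\nu$ by $\asymp B^D/Y$ disjoint progressions
\[\cP=\{(u_0+Qj,\Bv):0\le j<Y\},\]
all lying in a slightly larger weighted box. Those with $A(\Bv)=0$ contribute $O(B^{n-1}\log B)$ to our sum, by Lemma \ref{divis}(a) and Proposition \ref{model}(a). On each of the others, $\Phi$ runs through an arithmetic progression with first term $m_0=\Phi(u_0,\Bv)$ and common difference $\pm q$, where $q=|A(\Bv)|Q/\kappa\in\bN$. We may discard $\cP$ if $m_0\notin\bZ$.

By Proposition \ref{model}(a) and (b), each remaining $\cP$ contributes
\begin{equation}\label{piece}
\ll B^{n-D}\Bigl(\Bigl|\sum_{\cP}(\vartheta-\vartheta_w)(\Phi)\Bigr|+\frac1L\sum_{\cP}(\vartheta+\vartheta_w)(\Phi)\Bigr).
\end{equation}
Periodicity gives
\begin{equation}\label{Cramer}
\frac1Y\sum_{\cP}\vartheta_w(\Phi)=\mathbf1_{\gcd(m_0,q,W)=1}\prod_{p\mid q,\ p\le w}\Bigl(1-\frac1p\Bigr)^{-1}+o(1).
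\end{equation}
We have $\log Y\gg\log B$ and $\Phi\ll B^d$. So \eqref{Cramer} and the Brun--Titchmarsh inequality give, for every $\cP$,
\begin{equation}\label{BT}
\frac1Y\sum_{\cP}(\vartheta+\vartheta_w)(\Phi)\ll\frac q{\varphi(q)}\ll\frac{|A(\Bv)|}{\varphi(|A(\Bv)|)}\log L.
\end{equation}

Let $X$ be a large constant multiple of $B^d$. Take $\cD(X)$ from Lemma \ref{PNT}, with $0<\delta<e/d-7/12$, $\ep=1/w$ and $\eta X=B^d/(2w)$. Call $\cP$ \emph{good} if
\begin{itemize}
\item[(i)] no prime $p>w$ divides both $A(\Bv)$ and $C(\Bv)$;
\item[(ii)] $\sum_{p\mid A(\Bv),\,p>w}1/p\le w^{-1/2}$;
\item[(iii)] $|m_0|\ge B^d/w$;
\item[(iv)] no member of $\cD(X)$ divides $q$.
\end{itemize}
We claim that the proportion of $\cP$ which are not good is at most $\epsilon(w)+o(1)$, where $\epsilon(w)\to0$ as $w\to\infty$.

For (i), this is Lemma \ref{Ekedahl}. The sum in (ii) has mean $O(1/w)$ by Lemma \ref{divis}(a), since $A(\Bv)$ has $O(1)$ prime factors exceeding $B$. If (iii) fails, then $|\Phi|\le2B^d/w$ throughout $\cP$, because $qY\ll B^d/w^2$. After scaling the coordinates by $B^{-d_i}$, the progression then lies in a bounded set on which the leading weighted part of $\Phi$ has size at most $3/w$. The measure of this set tends to zero as $w\to\infty$. If (iv) fails, then $A(\Bv)$ is divisible by $q_1/\gcd(q_1,Q)$ for some $q_1\in\cD(X)$. By Lemma \ref{divis}(b) this has probability $o(1)$. The claim follows.

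Let $\cP$ be good. A prime $p>w$ dividing $q$ and $m_0$ would divide $A(\Bv)$ and $C(\Bv)$. Hence $\gcd(m_0,q)=1$ if and only if $\gcd(m_0,q,W)=1$. By (iii), $\Phi$ has constant sign on $\cP$. By (iii) and (iv), Lemma \ref{PNT} applies with $Z=qY$, and we obtain
\[\frac1Y\sum_{\cP}\vartheta(\Phi)=\mathbf1_{\gcd(m_0,q)=1}\frac q{\varphi(q)}\bigl(1+O(1/w)\bigr)+o(1).\]
Comparing this with \eqref{Cramer} and using (ii), we find that
\[\frac1Y\sum_{\cP}(\vartheta-\vartheta_w)(\Phi)\ll w^{-1/2}\frac q{\varphi(q)}.\]

Now sum \eqref{piece} over all $\cP$. We use the last estimate for the first term when $\cP$ is good, and \eqref{BT} in all other cases. By Lemma \ref{divis}(c) and the Cauchy--Schwarz inequality, the upper limit in the proposition is
\[\ll\bigl(L^{-1}+w^{-1/2}+\epsilon(w)^{1/2}\bigr)\log L.\]
Let $w\to\infty$, and then let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
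The mean value of $\vartheta_w(F(\Bx))$ is the product of the factors of $\fS_F$ with $p\le w$. This tends to $\fS_F$ by Lemma \ref{LW}. So Proposition \ref{compare} gives
\[\sum_{\Bx\in B\cB\cap\bZ^n}\vartheta(F(\Bx))=(\fS_F\vol(\cB)+o(1))B^n.\]
By rescaling, this holds for all boxes. Since $\vartheta\ge0$, approximation from inside and outside extends it to all parallelepipeds. We may therefore undo the change of variables and take $\cB=[-1,1]^n$.

On $[-B,B]^n$ we have $\log|F(\Bx)|\le d\log B+O(1)$. For fixed $0<\ep<1$, only $O(B^{n-\ep/d})$ integer points have $|F(\Bx)|\le B^{d-\ep}$. To see this, count along lines in an integral direction on which the leading form does not vanish. We can now remove the logarithmic weights, and \eqref{BH} follows.
\end{proof}

\section{Hooley's sieve}\label{Sieve}

Suppose that $F$ is not exceptional in the sense of Theorem \ref{MT2}, and apply Proposition \ref{model}. Choose $\kappa\in\bN$ so that $\Psi=\kappa\Phi$ has integer coefficients. Let $\cU$ be a weighted box \eqref{box} containing the image under $\BG$ of the integer points of the original cube.

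This time $\Psi$ involves a variable $u$ of weight $e\ge d/(k+1)$. Let $\Bv$ denote the other variables, and put $U=cB^e$. On $\cU$ we have
\begin{equation}\label{size}
|u|\le U,\qquad\Psi(u,\Bv)\ll U^{k+1}.
\end{equation}
Write $\Psi'=\partial\Psi/\partial u$. Since $\Psi$ is irreducible, it is coprime to $\Psi'$. So their resultant $E(\Bv)$ with respect to $u$ is a non-zero polynomial.

\begin{proposition}\label{large}
We have
\[\lim_{M\to\infty}\limsup_{B\to\infty}\bP\bigl(p^k\mid\Psi(u,\Bv)\text{ for some prime }p>M\bigr)=0.\]
\end{proposition}

The argument follows Hooley's treatment of $(d-1)$-free values; see \cite{Hoo} and \cite{LX2}. The variables $\Bv$ may be much shorter than the moduli that occur, so we fix them, after first discarding a small set.

Let $\rho_{\Bv}(a)$ be the number of $u$ modulo $a$ such that $a\mid\Psi(u,\Bv)$ and $\gcd(a,\Psi'(u,\Bv))=1$. This function is multiplicative, and Hensel's lemma gives $\rho_{\Bv}(p^i)=\rho_{\Bv}(p)\le d$. Put $\omega=\log\log B$.

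\begin{lemma}\label{typical}
All but a proportion $o(1)$ of the vectors $\Bv$ satisfy
\begin{equation}\label{typ}
\sum_{p\le U}\frac{\rho_{\Bv}(p)}p\le\log\log B+\log\omega
\qquad\text{and}\qquad
\sum_{\substack{p\mid E(\Bv)\\ \omega^{1/3}<p\le B}}p^{-1/2}\le1.
\end{equation}
\end{lemma}

\begin{proof}
The second sum has mean $o(1)$, by Lemma \ref{divis}(a).

In the first sum, the primes $p>B^{1/2}$ contribute $O(1)$. Let $\overline\rho(p)$ be the mean of $\rho_{\Bv}(p)$ over $\Bv$ modulo $p$. Then $\overline\rho(p)\le\rho_\Psi(p)p^{1-r}$, so Lemma \ref{LW} gives
\[\sum_{p\le B^{1/2}}\frac{\overline\rho(p)}p\le\log\log B+O(1).\]
The function $X_p=\rho_{\Bv}(p)-\overline\rho(p)$ is bounded and has period $p$ in $\Bv$. By the Chinese remainder theorem, $\bE X_pX_{p'}\ll pp'/B$ for $p\ne p'$. Hence $\sum_{p\le B^{1/2}}X_p/p$ has bounded mean square, and Chebyshev's inequality completes the proof.
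\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Put $\xi=U(\log U)^{1/2}$, and fix $M\ge2$ and $T\in\bN$. We first remove the points of $\cU$ at which
\begin{itemize}
\item[(i)] some prime $p>M$ divides both $\Psi$ and $\Psi'$;
\item[(ii)] $p^T\mid\Psi$ for some prime $p\le M$; or
\item[(iii)] $p^2\mid\Psi$ and $p\nmid\Psi'$ for some prime $M<p\le\xi$.
\end{itemize}
By Lemma \ref{Ekedahl}, the upper density of (i) tends to zero as $M\to\infty$. By Lemma \ref{divis}(b), that of (ii) is at most $1/M$ if $T$ is large in terms of $M$. For each $\Bv$, the number of $u$ satisfying (iii) is
\[\ll\sum_{M<p\le\xi}\Bigl(\frac U{p^2}+1\Bigr)\ll\frac UM+\frac U{(\log U)^{1/2}}.\]
By Lemma \ref{typical}, it now suffices to fix $\Bv$ satisfying \eqref{typ} and to show that only $o(U)$ of the remaining $u$ have $p^k\mid\Psi(u,\Bv)$ for some $p>\xi$, uniformly in $\Bv$.

For such $u$ we can write
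\[\Psi(u,\Bv)=a_0ap^k,\]
where $a_0$ is a positive or negative divisor of $\prod_{\ell\le M}\ell^T$, the product being over primes, and $a\in\bN$ has no prime factor up to $M$. There are $O_{M,T}(1)$ choices for $a_0$, so we fix one. By \eqref{size} we have $a\ll U/\log U$. Since (i) fails, $u$ lies in one of $\rho_{\Bv}(a)$ classes modulo $a$.

Consider the range $2^{-j-1}U<a\le2^{-j}U$, where necessarily $\omega\ll j\ll\log B$. Let $\cL$ be the set of primes $\ell\equiv1\pmod k$ in $(j^{1/2},2j^{1/2}]$ which do not divide $E(\Bv)$. By \eqref{typ}, the last condition excludes at most $2j^{1/4}$ primes. For large $B$ we therefore have
\[\#\cL\ge j^{1/3},\qquad\sum_{\ell\in\cL}\frac1\ell\ll1,\qquad\prod_{\ell\in\cL}\ell\le2^j\le\frac Ua.\]

If $\ell\in\cL$, then $\Psi(u,\Bv)$ is separable and non-constant as a polynomial in $u$ over $\bF_\ell$. Suppose also that $\ell\nmid a$. By Weil's bound for character sums, $\Psi(u,\Bv)/(a_0a)$ is a $k$-th power modulo $\ell$ for at most
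\[\ell/k+O(\ell^{1/2})\le2\ell/3\]
residues $u$. By the Chinese remainder theorem, the number of $u$ belonging to a given $a$ is thus
\[\ll\frac Ua\Bigl(\frac23\Bigr)^{\#\cL}g(a),\qquad\text{where}\quad g(a)=\rho_{\Bv}(a)\prod_{\ell\in\cL,\ \ell\mid a}\frac32.\]

The function $g$ is multiplicative, and it is at most $3d/2$ on prime powers. For $Z=2^{-j}U\ge1$, the standard mean value bound for such functions \cite[Theorem 01]{HT}, together with \eqref{typ}, gives
\[\sum_{a\le Z}g(a)\ll\frac Z{\log2Z}\exp\Bigl(\sum_{p\le Z}\frac{g(p)}p\Bigr)\ll\frac{Z\omega\log B}{\log2Z}\ll Zj^2.\]
In the last step we used $\omega\ll j$ and $\log B\le\log Z+j\log2$. The total number of $u$ is therefore
\[\ll U\sum_{j\gg\omega}j^2\Bigl(\frac23\Bigr)^{j^{1/3}}=o(U).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
For fixed $M$, the points $\Bx$ such that $p^k\nmid F(\Bx)$ for all $p\le M$ have density $\prod_{p\le M}(1-\rho_F(p^k)p^{-nk})$. If $p^k\mid F(\Bx)$ for some $p>M$, then $\BG(\Bx)$ belongs to the set considered in Proposition \ref{large}. We have $\#\cU\ll B^D$, and by Proposition \ref{model}(a) each point of $\cU$ has $O(B^{n-D})$ preimages. The upper density of such $\Bx$ therefore tends to zero as $M\to\infty$. This proves \eqref{KF}.
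\end{proof}

\end{document}
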